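\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\me}{\mathrm{e}}
\newcommand{\mi}{\mathrm{i}}
\newcommand{\dif}{\mathop{}\!\mathrm{d}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\db}{\bar\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}
\title[Sharp global well-posedness for periodic DS II]{On sharp global well-posedness for the Davey--Stewartson II equation on $\TT^2$}
\author{Claude}
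\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Davey--Stewartson II equation, a cubic hyperbolic Schr\"odinger equation, is globally well-posed in the critical space $L^2(\TT^2)$. This holds for all data in the defocusing case, and below the mass of the lump in the focusing case. Higher Sobolev norms stay bounded for all time. We also construct blow-up solutions which show that the mass threshold is sharp.
\end{abstract}
\maketitle

\section{Introduction}

The low regularity theory of nonlinear Schr\"odinger equations on tori goes back to Bourgain~\cite{Bou}, who showed that the cubic equation on $\TT^2$ is locally well-posed in $H^s$ for $s>0$. Herr-Kwak found the sharp $L^4$ Strichartz estimate~\cite{HK1}, and then obtained global solutions for large data in the same range of $s$~\cite{HK2}. Their estimate loses a factor $(\log N)^{1/4}$, so it does not reach the critical space $L^2$.

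Much less is known when the dispersion is hyperbolic. Bourgain-Demeter~\cite{BD} proved the Strichartz estimates up to a factor $N^\varepsilon$. Liu-Zheng removed this factor on $\TT^3$~\cite{LZ1} and for symmetric signatures~\cite{LZ2}, and derived optimal local well-posedness results. See~\cite{LSW} for the role of the shape of the torus. On the standard torus the nonlinear theory meets two obstacles, both visible for
\begin{equation}\label{HNLS}
\mi\partial_tu+\Box u=|u|^2u,\qquad \Box=\partial_{x_1}^2-\partial_{x_2}^2,\qquad x\in\TT^2 .
\end{equation}
First, the null lines of $\Box$ cost $1/4$ of a derivative in the $L^4$ estimate~\cite{GT,Wang}. Equation \eqref{HNLS} is locally well-posed in $H^s$ for $s>1/2$ (Wang~\cite{Wang}) and exhibits norm inflation for $0<s\le1/2$ (Shen-Wang~\cite{SW}), although scaling suggests $s=0$. Second, the energy is indefinite, so it cannot be used to continue local solutions.

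In this paper we overcome both obstacles for the Davey--Stewartson II equation
\begin{equation}\label{DS}
\mi\partial_tu+\Box u=\sigma\,u\,E(|u|^2),\qquad u(0)=\phi,\qquad x\in\TT^2=(\RR/2\pi\ZZ)^2,
\end{equation}
the cubic hyperbolic Schr\"odinger equation which describes wave packets on shallow water~\cite{DS}. Here $E=\Delta^{-1}\Box$ is the Fourier multiplier with symbol
\[
m(k)=\frac{k_1^2-k_2^2}{k_1^2+k_2^2},\qquad m(0)=0 .
\]
Any other real value of $m(0)$ only multiplies $u$ by a time-dependent phase. The equation is defocusing if $\sigma=1$ and focusing if $\sigma=-1$. Its critical space is $L^2$.

On $\RR^2$, equation \eqref{DS} can be solved by inverse scattering~\cite{FA}. In the defocusing case, Perry~\cite{Perry} proved global well-posedness in a weighted space, and Nachman-Regev-Tataru~\cite{NRT} proved it in $L^2(\RR^2)$. In the focusing case there is a stationary lump $\sqrt8/(1+|x|^2)$ of mass $8\pi$, and Ozawa~\cite{Oz} found a blow-up solution of the same mass. For the hyperbolic-elliptic Davey--Stewartson system on the torus, local results are due to Godet~\cite{Godet} and Liu-Zheng~\cite{LZ2}, and finite-gap methods are used in~\cite{GSa}. To our knowledge, global existence for general large periodic data was not known, even for smooth data.

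We call $\phi\in L^2(\TT^2)$ \emph{admissible} if $\sigma=1$, or if $\sigma=-1$ and $\int_{\TT^2}|\phi|^2\dif x<8\pi$. The spaces $X^s$, and the meaning of the nonlinearity for rough functions, are given in Section~\ref{sec:local}. The following is our main result.

\begin{thm}\label{thm:gwp}
Let $s\ge0$ and let $\phi\in H^s(\TT^2)$ be admissible. Then \eqref{DS} has a global solution $u\in C(\RR;H^s)\cap X^s_{\mathrm{loc}}$, which is unique in $C(\RR;L^2)\cap X^0_{\mathrm{loc}}$. For every $T>0$, the map $\phi\mapsto u$ is continuous from the admissible subset of $H^s$ to $C([-T,T];H^s)$.
\end{thm}

Equation \eqref{HNLS} has the solutions $f\me^{-\mi t|f|^2}$ with $f=f(x_1+x_2)$, whose Sobolev norms are in general unbounded. This does not happen for \eqref{DS}.

\begin{thm}\label{thm:bound}
In Theorem~\ref{thm:gwp}, the orbit $\{u(t)\mid t\in\RR\}$ is precompact in $H^s(\TT^2)$. Moreover, if $\cK\subset L^2(\TT^2)$ is a compact set of admissible data, then
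\begin{equation}\label{Hsbound}
\sup_{t\in\RR}\|u(t)\|_{H^s}\le C(\cK,s)\|\phi\|_{H^s},\qquad\forall\phi\in\cK\cap H^s .
\end{equation}
\end{thm}

The number $8\pi$ cannot be increased.

\begin{thm}\label{thm:blow}
Let $\sigma=-1$ and $\varepsilon>0$. There are $T>0$, $u_*\in L^\infty(\TT^2)$ and a smooth solution $u$ of \eqref{DS} on $[0,T)\times\TT^2$ such that $\|u(0)\|_{L^2}^2<8\pi+\varepsilon$ and, in the sense of measures,
\[
|u(t)|^2\rightharpoonup 8\pi\delta_0+|u_*|^2\qquad\text{as }t\to T .
\]
\end{thm}

\begin{remark}
The range $s\ge0$ is also optimal. If $u$ is independent of $x_2$ and $\mu$ is the mean of $|u|^2$, then $\me^{\mi\sigma\mu t}u$ solves the Wick ordered cubic equation on $\TT$, whose flow is weakly continuous in $L^2$ by~\cite{OS}. The data $\varepsilon(1+\me^{\mi Nx_1})$ converge to the stationary solution $\varepsilon$ in $H^s$ for every $s<0$. The corresponding solutions converge weakly to $\varepsilon\me^{-\mi\sigma\varepsilon^2t}$ instead.
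\end{remark}

\begin{remark}
We do not treat focusing data of mass exactly $8\pi$. Our arguments use the integrability of \eqref{DS}, and they do not decide whether smooth solutions of \eqref{HNLS} are global.
\end{remark}

The proof of Theorem~\ref{thm:gwp} has two parts. The first is a trilinear estimate without loss in $L^2$. As in \cite{HK1,LZ1}, interacting frequencies form a parallelogram, and the losses in the $L^4$ estimate come from the resonant ones. For \eqref{DS}, the symmetrized interaction coefficient vanishes on every nontrivial resonant parallelogram. This is a classical sign of integrability~\cite{Schul}. We turn it into a difference in time, after which an $L^4_tL^\infty_x$ estimate suffices.

The resulting time of existence depends on the profile of the data, so the second part is to prove that orbits are precompact in $L^2$. The flow preserves the Floquet spectrum of a Dirac operator. We show that this spectrum survives weak $L^2$ limits, and that it determines the $L^2$ norm of the potential. Hence a weak limit along an orbit cannot lose mass.

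Several ideas in the second part have earlier sources. The mass is known to appear in the asymptotics of the spectrum from the theory of Willmore tori~\cite{GSc,Tai1}, where Schmidt~\cite{Schm} also studied weak limits of $L^2$ potentials. For the use of spectral invariants to obtain equicontinuity, see~\cite{KV2}. Our high frequency analysis is a Lyapunov--Schmidt reduction as in~\cite{KM}, with multilinear bounds in the spirit of~\cite{Brown,NRT}. Theorem~\ref{thm:blow} relies on a Darboux transformation which becomes singular at one point of space-time. Taimanov~\cite{Tai2} used a mechanism of this kind on $\RR^2$.

The paper is organized as follows. Section~\ref{sec:local} contains the trilinear estimate and the local theory. Section~\ref{sec:spec} studies the spectrum of the Dirac operator. The three theorems are proved in Section~\ref{sec:global}.

\section{Local Well-posedness}\label{sec:local}

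\subsection{Notations}
We write $A\lesssim B$ or $A=O(B)$ for $|A|\le CB$, and subscripts show the dependence of $C$ on parameters. The torus carries Lebesgue measure. The mean of $f$ is denoted by $[f]$, and
\[
\hat f(\xi)=[\me^{-\mi\xi\cdot x}f],\qquad \|f\|_{H^s}^2=4\pi^2\sum_{\xi\in\ZZ^2}\langle\xi\rangle^{2s}|\hat f(\xi)|^2,\qquad\langle\xi\rangle=(1+|\xi|^2)^{1/2}.
\]
The sharp Fourier projections to a set $S$, to $\{|\xi|\le N\}$ and to $\{|\xi|>N\}$ are $P_S$, $P_{\le N}$ and $P_{>N}$. The symbol of $\me^{\mi t\Box}$ is $\me^{-\mi th(k)}$, where $h(k)=k_1^2-k_2^2$.

\subsection{Function spaces}
Let $U^p$ and $V^p$ be the atomic space and the space of right continuous functions of bounded $p$-variation from~\cite{HHK}. Following~\cite{HTT}, we set
\[
\|u\|_{X^s}^2=4\pi^2\sum_\xi\langle\xi\rangle^{2s}\|\me^{\mi th(\xi)}\hat u(t,\xi)\|_{U^2}^2 ,
\]
and define $Y^s$ by replacing $U^2$ with $V^2$. The restriction of $X^s$ to an interval $I$ is $X^s(I)$, and $u\in X^s_{\mathrm{loc}}$ means that $u\in X^s(I)$ for all bounded $I$. We use the following facts from \cite{HHK,HTT}; see also \cite[Section 3.1]{LZ1}.

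\begin{prop}\label{prop:spaces}
Let $I=[0,T)$.
\begin{enumerate}[(i)]
\item We have $X^s\hookrightarrow Y^s\hookrightarrow L^\infty H^s$ and $\|\me^{-\mi t\Box}u\|_{U^4(\RR;L^2)}\lesssim\|u\|_{Y^0}$. Multiplication by $1_I(t)$ is bounded on $Y^s$, uniformly in $T$.
\item We have $\|\me^{\mi t\Box}\phi\|_{X^s(I)}\le\|\phi\|_{H^s}$, and for $f\in L^1(I;H^s)$,
\[
\Big\|\int_0^t\me^{\mi(t-t')\Box}f(t')\dif t'\Big\|_{X^s(I)}\le\sup_{\|v\|_{Y^{-s}}\le1}\Big|\int_{I\times\TT^2}f\bar v\dif x\dif t\Big| .
\]
\end{enumerate}
\end{prop}

For $\tau\in\RR$ put $u^\tau(t)=\me^{\mi\tau\Box}u(t-\tau)$. This translates each function $a(t)=\me^{\mi th(\xi)}\hat u(t,\xi)$ by $\tau$, so it preserves the $Y^0$ norm. Since
\[
\int_\RR|a(t-\tau)-a(t)|^2\dif t=\int_0^{|\tau|}\sum_{j\in\ZZ}|a(t+(j-1)\tau)-a(t+j\tau)|^2\dif t\le|\tau|\|a\|_{V^2}^2,
\]
we have
\begin{equation}\label{shift}
\|u^\tau-u\|_{L^2(\RR\times\TT^2)}\le|\tau|^{1/2}\|u\|_{Y^0}.
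\end{equation}

\subsection{Strichartz estimate}
Null lines cause no loss in the following scale-invariant estimate. The proof is the standard major arc argument.

\begin{lem}\label{lem:str}
Let $K\ge1$, let $C$ be a square of side at most $K$, and let $I$ be an interval of length at most $1$. Then
\[
\|P_Cu\|_{L^4(I;L^\infty(\TT^2))}\lesssim K^{1/2}\|P_Cu\|_{Y^0}.
\]
\end{lem}
\begin{proof}
By Proposition~\ref{prop:spaces}(i) and the atomic structure of $U^4$, we may assume $u=\me^{\mi t\Box}\phi$. By Galilean invariance we may assume $C\subset[-K,K]^2$. Fix an even real function $\eta\in C_c^\infty(\RR)$ equal to $1$ on $[-1,1]$, and put
\[
w(t)=\sup_{y}\Big|\sum_{n\in\ZZ}\eta(n/K)^2\me^{\mi(ny-n^2t)}\Big|^2 .
\]
The kernel of $\me^{\mi t\Box}\eta(D_1/K)^2\eta(D_2/K)^2$ is bounded by $w(t)$. Write $t/2\pi=c/d+\delta$ with $c,d$ coprime, $1\le d\le K$ and $|\delta|\le1/(dK)$. The Weyl bound \cite[Lemma 3.18]{Bou} (see also~\cite{KV1}) gives
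\[
w(t)\lesssim\min\{K^2/d,\ 1/(d|\delta|)\}.
\]
Hence
\[
|\{|t|\le1\mid w(t)>\lambda\}|\lesssim\sum_{d\lesssim K^2/\lambda}d\cdot\frac1{d\lambda}\lesssim\frac{K^2}{\lambda^2}.
\]
By the weak Young inequality, convolution with $w1_{[-1,1]}$ maps $L^{4/3}$ to $L^4$ with norm $O(K)$. The $TT^*$ argument completes the proof.
\end{proof}

\subsection{Multilinear estimates}
Define
\begin{gather*}
\cN(u_1,u_2,u_3)=\tfrac12\big(u_3E(u_1\bar u_2)+u_1E(u_3\bar u_2)\big),\\
\cI(u_1,u_2,u_3)(t)=\int_0^t\me^{\mi(t-t')\Box}\cN(u_1,u_2,u_3)(t')\dif t' .
\end{gather*}

\begin{prop}\label{prop:tri}
Let $s\ge0$ and $I=[0,T)$ with $T\le1$. If $u_1,u_2,u_3\in X^s(I)$ have bounded spatial Fourier support, then
\begin{equation}\label{tri}
\|\cI(u_1,u_2,u_3)\|_{X^s(I)}\lesssim_s\sum_{j=1}^3\|u_j\|_{X^s(I)}\prod_{i\ne j}\|u_i\|_{X^0(I)} .
\end{equation}
\end{prop}
\begin{proof}
By Proposition~\ref{prop:spaces}, it suffices to consider
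\[
\Lambda=\int_{\RR\times\TT^2}\cN(u_1,u_2,u_3)\bar u_4\dif x\dif t,
\]
where all $u_j$ are supported in $0\le t\le1$, and to show that
\begin{equation}\label{goal}
|\Lambda|\lesssim_s\|u_4\|_{Y^{-s}}\sum_{j=1}^3\|u_j\|_{Y^s}\prod_{i\le3,\ i\ne j}\|u_i\|_{Y^0}.
\end{equation}
Write $\hat u_j(t,\xi)=\me^{-\mi th(\xi)}a_j(t,\xi)$. The interacting frequencies are the vertices
\[
\xi_1=\xi_2+k,\qquad\xi_2,\qquad\xi_3=\xi_2+l,\qquad\xi_4=\xi_2+k+l
\]
of a parallelogram, and
\[
\Omega:=-h(\xi_1)+h(\xi_2)-h(\xi_3)+h(\xi_4)=2(k_1l_1-k_2l_2).
\]
With $\Pi(t)=a_1(t,\xi_1)\overline{a_2(t,\xi_2)}a_3(t,\xi_3)\overline{a_4(t,\xi_4)}$, we have
\[
\Lambda=2\pi^2\sum_{\xi_2,k,l}\big(m(k)+m(l)\big)\int_\RR\me^{\mi t\Omega}\,\Pi(t)\dif t .
\]
Since $|m|\le1$, the terms with $k=0$ or $l=0$ satisfy \eqref{goal} by Cauchy-Schwarz. For $k,l\ne0$ we have the key identity
\begin{equation}\label{null}
m(k)+m(l)=\frac{2(k_1^2l_1^2-k_2^2l_2^2)}{|k|^2|l|^2}=\Omega\,\frac{k\cdot l}{|k|^2|l|^2}.
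\end{equation}
Take a smooth $\chi$ supported in $\{1/2\le|k|\le2\}$ with $\sum_K\chi(k/K)=1$ for $|k|\ge1$, where $K\ge1$ is dyadic. Let $\Lambda_{K,L}$ be the form obtained by inserting $\chi(k/K)\chi(l/L)$. Exchanging $u_1$ and $u_3$ if necessary, we consider only $K\le L$.

\textbf{Step 1.} Suppose that each $u_j$ has Fourier support in a square of side at most $K$. We claim that
\begin{equation}\label{block}
|\Lambda_{K,L}|\lesssim(K/L)^{1/2}\prod_{j=1}^4\|u_j\|_{Y^0}.
\end{equation}
On the support of the cutoffs we have $|\Omega|\le M:=8KL$. Choose a Schwartz function $\varphi$ with $\int\varphi(\tau)\me^{\mi\tau\omega}\dif\tau=\omega$ for $|\omega|\le1$. Then $\int\varphi=0$, and so
\begin{equation}\label{diff}
\Omega\int\me^{\mi t\Omega}\,\Pi(t)\dif t=M\int\varphi(\tau)\int\me^{\mi t\Omega}\big(\Pi(t-\tau/M)-\Pi(t)\big)\dif t\dif\tau .
\end{equation}
The remaining symbol is
\[
\frac{k\cdot l}{|k|^2|l|^2}\chi(k/K)\chi(l/L)=\frac1{KL}\Theta(k/K,l/L)
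\]
for a fixed $\Theta\in C_c^\infty(\RR^4)$. By Fourier inversion, $\Theta(k/K,l/L)$ is a superposition of characters $\me^{\mi(y\cdot k+y'\cdot l)}$ with total weight $O(1)$. Each character can be absorbed by translating $u_1,u_2,u_3$ in space, which changes neither their norms nor their Fourier supports. We now insert \eqref{null} and \eqref{diff} into $\Lambda_{K,L}$ and sum over the frequencies. Since $M=8KL$, it remains to bound
\[
\int|\varphi(\tau)|\,\Big|\int_{\RR\times\TT^2}\Big(u_1^{\tau/M}\overline{u_2^{\tau/M}}u_3^{\tau/M}\overline{u_4^{\tau/M}}-u_1\bar u_2u_3\bar u_4\Big)\dif x\dif t\Big|\dif\tau .
\]
The inner integrand telescopes into four products, each containing one difference $u_j^{\tau/M}-u_j$. We put the difference in $L^2_tL^2_x$ by \eqref{shift}. Each of the other three factors is supported in a time interval of length $1$. We put one of them in $L^\infty_tL^2_x$ and two in $L^4_tL^\infty_x$ by Lemma~\ref{lem:str}. This gives $M^{-1/2}K\prod_j\|u_j\|_{Y^0}$, and \eqref{block} follows.

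\textbf{Step 2.} For general $u_j$, tile the plane by squares of side $K/100$ and decompose all four functions accordingly. Consider the quadruples $(C_1,C_2,C_3,C_4)$ of squares which contribute to $\Lambda_{K,L}$. Each of the pairs $(C_1,C_4)$ and $(C_2,C_3)$ determines the other up to $O(1)$ choices. Also $L/4\le|\xi-\xi'|\le4L$ for all $(\xi,\xi')$ in $C_1\times C_4$ or in $C_2\times C_3$. Thus \eqref{block} and Cauchy-Schwarz give
\[
|\Lambda_{K,L}|\lesssim(K/L)^{1/2}\,b_L(u_1,u_4)\,b_L(u_2,u_3),
\]
where
\[
b_L(u,v)^2=\sum_{L/4\le|\xi-\xi'|\le4L}\|P_{\{\xi\}}u\|_{Y^0}^2\|P_{\{\xi'\}}v\|_{Y^0}^2 .
\]
Clearly $\sum_Lb_L(u,v)^2\lesssim\|u\|_{Y^0}^2\|v\|_{Y^0}^2$. Summing first over $K\le L$ and then over $L$, we obtain \eqref{goal} for $s=0$.

For $s>0$, note that in each quadruple there is $j\in\{2,3\}$ such that $C_j$ has distance at least $L/8$ from the origin. The square $C_4$ is within distance $O(L)$ of $C_j$, and therefore
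\[
\|P_{C_j}u_j\|_{Y^0}\|P_{C_4}u_4\|_{Y^0}\lesssim_s\|P_{C_j}u_j\|_{Y^s}\|P_{C_4}u_4\|_{Y^{-s}} .
\]
The same summation proves \eqref{goal}.
\end{proof}

Since $P_{\le N}u\to u$ in $X^s$, the operator $\cI$ extends by continuity to $X^s(I)^3$. The extension satisfies \eqref{tri} and takes values in $C(I;H^s)$. By a solution of \eqref{DS} we mean a function in $C(I;L^2)\cap X^0(I)$ such that
\begin{equation}\label{duh}
u=\me^{\mi t\Box}\phi-\mi\sigma\cI(u),\qquad\cI(u):=\cI(u,u,u).
\end{equation}
Longer intervals are treated by subdivision, and negative times by the symmetry $u(t)\mapsto\overline{u(-t)}$.

\subsection{The contraction argument}

\begin{prop}\label{prop:lwp}
Let $s\ge0$ and $A,N\ge1$. There are $\delta=\delta(s,A)>0$ and $T=T(s,A,N)>0$ with the following property. If $\phi\in H^s$ satisfies
\begin{equation}\label{data}
\|\phi\|_{L^2}\le A,\qquad\|P_{>N}\phi\|_{L^2}\le\delta,
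\end{equation}
then \eqref{DS} has a solution $u\in C([0,T);H^s)$ with $\|u\|_{X^s([0,T))}\le2\|\phi\|_{H^s}$. For two such data,
\begin{equation}\label{lip}
\|u-u'\|_{X^s([0,T))}\lesssim_{s,A}(1+\|\phi\|_{H^s}+\|\phi'\|_{H^s})\|\phi-\phi'\|_{H^s}.
\end{equation}
Solutions are unique on any interval.
\end{prop}
\begin{proof}
We argue as in \cite{HTT,LZ1}. If two of three functions $f_1,f_2,f_3$ have frequencies at most $N$ and $f_j$ is the remaining one, then $|m|\le1$ and Young's inequality give
\begin{equation}\label{low}
\|\cN(f_1,f_2,f_3)\|_{H^s}\lesssim_sN^{2s+2}\|f_j\|_{H^s}\prod_{i\ne j}\|f_i\|_{L^2}.
\end{equation}
Let $\delta\le1$, and let $\mathcal S$ be the set of $u\in C([0,T);L^2)\cap X^0([0,T))$ with $\|u\|_{X^0}\le2A$ and $\|P_{>N}u\|_{X^0}\le2\delta$. We split $u,v\in\mathcal S$ into their parts $P_{\le N}$ and $P_{>N}$. We use \eqref{low} for the terms with two low frequency factors, and \eqref{tri} for the others. With $\kappa=C_s(A\delta+TN^{2s+2}A^2)$, this yields
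\begin{align*}
\|\cI(u)\|_{X^0}&\le C(A\delta^2+TN^2A^3),\\
\|\cI(u)\|_{X^s}&\le\kappa\|u\|_{X^s},\\
\|\cI(u)-\cI(v)\|_{X^0}&\le\kappa\|u-v\|_{X^0},\\
\|\cI(u)-\cI(v)\|_{X^s}&\le\kappa\|u-v\|_{X^s}+C_sA(\|u\|_{X^s}+\|v\|_{X^s})\|u-v\|_{X^0}.
\end{align*}
Choose $\delta$, and then $T$, so that the first right hand side is at most $\delta$ and $\kappa\le1/2$. Then \eqref{duh} defines a contraction of $\mathcal S$. By the second line the Picard iterates are bounded by $2\|\phi\|_{H^s}$ in $X^s$. By the last two lines they converge in $X^s$, and \eqref{lip} holds.

Any two solutions with the same data belong to $\mathcal S$ for some $A$ and $N$, so they agree for a short time. By continuity they agree on their common interval.
\end{proof}

On a precompact subset of $L^2$, condition \eqref{data} holds with uniform $A$ and $N$. This has two consequences for the maximal $L^2$ solution $u$ on $[0,T^*)$. First, it keeps the regularity of its data on all of $[0,T^*)$. In particular smooth data give smooth solutions, and these conserve mass since $E(|u|^2)$ is real. Second,
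\begin{equation}\label{cont}
\{u(t)\mid0\le t<T^*\}\text{ is precompact in }L^2\quad\Longrightarrow\quad T^*=\infty .
\end{equation}

\section{The Spectrum of the Dirac Operator}\label{sec:spec}

\subsection{Preparation}
We put $z=x_1+\mi x_2$, $\partial=\frac12(\partial_{x_1}-\mi\partial_{x_2})$ and $\db=\frac12(\partial_{x_1}+\mi\partial_{x_2})$. We also regard frequencies $k\in\ZZ^2$ as complex numbers, so that $\db$ and $\partial$ have the symbols $\mi k/2$ and $\mi\bar k/2$. With $q=u/\sqrt8$ and $r=\sigma\bar q$, equation \eqref{DS} becomes
\begin{equation}\label{DSq}
q_t=2\mi\big(\partial^2q+\db^2q+(g+\bar g)q\big),\qquad\db g=-2\partial(qr),\qquad[g]=0 .
\end{equation}
Indeed $\Box=2(\partial^2+\db^2)$ and $g+\bar g=-4E(qr)$. The focusing threshold is now $\|q\|_{L^2}^2<\pi$. Let
\[
\cD=\cD_q=\begin{pmatrix}\db&-q\\-r&\partial\end{pmatrix}.
\]
For $q\in L^2(\TT^2)$ and $(a,b)\in\CC^2$, let $\mathcal E_{a,b}(q)$ be the space of distributional solutions of $\cD_q\psi=0$ on the plane of the form
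\[
\psi=\me^{a\bar z+bz}\mu,\qquad\mu\in L^4(\TT^2;\CC^2).
\]
The \emph{spectrum} of $q$ is $\Sigma(q)=\{(a,b)\in\CC^2\mid\mathcal E_{a,b}(q)\ne0\}$. If $q$ is smooth, so are the elements of $\mathcal E_{a,b}(q)$.

We use the Lax representation of \eqref{DSq} in the following form, in which the subscripts $z,\bar z$ denote derivatives of the coefficients. Put
\[
\cA=2\mi\begin{pmatrix}\partial^2+g&q_{\bar z}-q\db\\ r\partial-r_z&-\db^2-\bar g\end{pmatrix},\qquad
\cB=2\mi\begin{pmatrix}\partial^2+g&q\partial+2q_z\\-r\db-2r_{\bar z}&-\db^2-\bar g\end{pmatrix}.
\]
Multiplying out, we find that $\cB\cD-\cD\cA$ is multiplication by the matrix
\[
2\mi\begin{pmatrix}-\db g-2\partial(qr)&-(\partial^2+\db^2+g+\bar g)q\\(\partial^2+\db^2+g+\bar g)r&\partial\bar g+2\db(qr)\end{pmatrix}.
\]
Thus every smooth solution of \eqref{DSq} satisfies
\begin{equation}\label{lax}
\cD_t=\cB\cD-\cD\cA .
\end{equation}

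\begin{prop}\label{prop:iso}
Let $q$ be a smooth solution of \eqref{DSq} on an interval. Then $\Sigma(q(t))$ is independent of $t$. Moreover, every element of $\mathcal E_{a,b}(q(t_0))$ extends, for $t$ near $t_0$, to a smooth function $\psi$ with $\psi(t)\in\mathcal E_{a,b}(q(t))$ and $\psi_t=\cA\psi$.
\end{prop}
\begin{proof}
Fix $(a,b)$ and conjugate all operators by $\me^{a\bar z+bz}$, so that they act on periodic functions. Then $\cD(t)\colon H^1\to L^2$ is elliptic of index zero. Let $n=\dim\ker\cD(t_0)$. We show that the dimension equals $n$ near $t_0$, which implies the first assertion. This is clear if $n=0$.

Otherwise, let $R_+\colon L^2\to\CC^n$ be the pairing with an orthonormal basis of $\ker\cD(t_0)$. Let $R_-$ be an isomorphism from $\CC^n$ onto $\ker\cD(t_0)^*$. For $t$ near $t_0$ the inverse
\[
\begin{pmatrix}\cD&-R_-\\R_+&0\end{pmatrix}^{-1}=\begin{pmatrix}*&Z\\-W&F\end{pmatrix}
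\]
exists. By ellipticity it is smooth in $t$ as a map from $H^j\times\CC^n$ to $H^{j+1}\times\CC^n$, for every $j\ge0$. We have $F(t_0)=0$ and
\[
\cD Z=R_-F,\qquad R_+Z=1,\qquad W\cD=FR_+,\qquad WR_-=1 .
\]
Differentiate the first identity and apply $W$. Since $R_+Z_t=0$, we get from \eqref{lax} that
\[
F_t=W\cD_tZ=(W\cB R_-)F-F(R_+\cA Z).
\]
This is a linear ordinary differential equation for the matrix $F$, so $F\equiv0$. Hence $Z(t)$ is an isomorphism from $\CC^n$ onto $\ker\cD(t)$.

Finally, \eqref{lax} gives $\cD(Z_t-\cA Z)=-\cB\cD Z=0$. Thus $Z_t-\cA Z=ZM$ for a smooth matrix $M(t)$, and $\psi=Zc$ solves $\psi_t=\cA\psi$ whenever $c_t=-Mc$.
\end{proof}

\subsection{Weak limits of potentials}
Admissibility enters the argument only in this subsection. In the focusing case we need a theorem of B\"ar.

\begin{thm}[\cite{Bar}]\label{thm:bar}
For any smooth Riemannian metric on $\mathbb S^2$, every eigenvalue $\lambda$ of the Dirac operator satisfies $\lambda^2\operatorname{Area}(\mathbb S^2)\ge4\pi$.
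\end{thm}

We use it in the following form. If $B\subset\CC$ is a disc, $V$ is smooth and positive on $\overline B$, and $f\in C_c^\infty(B)$, then
\begin{equation}\label{bar}
\pi\int V|f|^2\dif x\le\int_BV^2\dif x\int V^{-1}|\db f|^2\dif x .
\end{equation}
To see this, extend $V^2|\dif z|^2$ to a metric on the Riemann sphere whose area is arbitrarily close to $\int_BV^2$. Its Dirac operator is $V^{-3/2}D_0V^{1/2}$, where the flat operator satisfies $|D_0(f,0)|=2|\db f|$. Now apply Theorem~\ref{thm:bar} and the spectral theorem to the spinor $V^{-1/2}(f,0)$. By conjugation, \eqref{bar} also holds with $\partial$ in place of $\db$.

\begin{lem}\label{lem:rh}
Let $q$ be smooth with $\|q\|_{L^2(\TT^2)}\le A$, where $A^2<\pi$ if $\sigma=-1$. Let $B'\subset B$ be concentric discs of radii $1$ and $2$. Then every smooth solution of $\cD_q\psi=0$ satisfies
\[
\|\psi\|_{L^4(B')}\lesssim_A\|\psi\|_{L^2(B)} .
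\]
\end{lem}
\begin{proof}
The disc $B$ embeds in $\TT^2$, so $\|q\|_{L^2(B)}\le A$.

\textbf{Case 1: $\sigma=1$.} We use the similarity principle of Bers and Vekua. Each of the functions $w=\psi_1\pm\bar\psi_2$ satisfies $\db w=\pm q\bar w$. Hence $\db w=\beta w$ in $B$ for some $\beta$ with $|\beta|\le|q|1_B$. Let $f=(\pi z)^{-1}*\beta$. Then $\me^{-f}w$ is holomorphic in $B$, and $\|f\|_{H^1(B)}\lesssim A$. Trudinger's inequality gives $\|\me^{|f|}\|_{L^4(B)}\lesssim_A1$. Therefore
\[
\|w\|_{L^4(B')}\lesssim_A\|\me^{-f}w\|_{L^\infty(B')}\lesssim\|\me^{-f}w\|_{L^1(B)}\lesssim_A\|w\|_{L^2(B)} .
\]

\textbf{Case 2: $\sigma=-1$.} Choose $\varepsilon>0$ and $\theta<1$, depending only on $A$, such that $V=(|q|^2+\varepsilon^2)^{1/2}$ satisfies $\int_BV^2\le\theta^2\pi$. Let $f=\chi\psi$, where $\chi\in C_c^\infty(B)$ equals $1$ on $B'$. Then
\begin{equation}\label{cut}
\db f_1=qf_2+\psi_1\db\chi,\qquad\partial f_2=-\bar qf_1+\psi_2\partial\chi .
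\end{equation}
By \eqref{bar},
\[
\|V^{1/2}f_1\|_{L^2}\le\theta\|V^{1/2}f_2\|_{L^2}+C\varepsilon^{-1/2}\|\psi\|_{L^2(B)},
\]
and the same holds with $f_1$ and $f_2$ exchanged. Since $\theta<1$, we obtain
\[
\|qf\|_{L^{4/3}}\le\|V^{1/2}\|_{L^4(B)}\|V^{1/2}f\|_{L^2}\lesssim_A\|\psi\|_{L^2(B)} .
\]
The lemma follows from \eqref{cut}, because convolution with $1/|z|$ maps $L^{4/3}(\CC)$ to $L^4(\CC)$.
\end{proof}

\begin{prop}\label{prop:weak}
Let $q_n$ be smooth with $\|q_n\|_{L^2}\le A$, where $A^2<\pi$ if $\sigma=-1$. Suppose that $q_n\rightharpoonup q$ weakly in $L^2$, and that the points $(a_n,b_n)\in\Sigma(q_n)$ converge to $(a,b)$. Then $(a,b)\in\Sigma(q)$.
\end{prop}
\begin{proof}
Take periodic solutions $\mu^n$ of
\[
(\db+a_n)\mu^n_1=q_n\mu^n_2,\qquad(\partial+b_n)\mu^n_2=\sigma\bar q_n\mu^n_1,\qquad\|\mu^n\|_{L^2}=1 .
\]
By Lemma~\ref{lem:rh} they are bounded in $L^4(\TT^2)$. The right hand sides are then bounded in $L^{4/3}\subset H^{-1/2}$, so $\mu^n$ is bounded in $H^{1/2}$. A subsequence converges strongly in $L^2$ to some $\mu\in L^4$ with $\|\mu\|_{L^2}=1$. Since $q_n$ converges weakly in $L^2$, the products converge in the sense of distributions. Thus $\mu$ solves the limiting system.
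\end{proof}

\subsection{The spectrum at high frequencies}
In this subsection we fix a compact set $\cK\subset L^2(\TT^2)$, with no restriction on the mass. All constants may depend on $\cK$. The next result recovers from the spectrum both the mass and the size of the high Fourier coefficients.

\begin{prop}\label{prop:asym}
There is $R_0$ such that the following holds for all $q\in\cK$. For each $\xi\in\ZZ^2$ with $|\xi|\ge R_0$ and each $b$ with $|b|=1/8$, there is exactly one $a=a_\xi(b;q)$ such that
\begin{equation}\label{defa}
|a|\le1/8,\qquad(a,\ b+\mi\bar\xi/2)\in\Sigma(q).
\end{equation}
It is continuous in $b$ and has the following properties.
\begin{enumerate}[(i)]
\item With $\Gamma_R=\{\xi\in\ZZ^2\mid R\le|\xi|<2R\}$,
\begin{equation}\label{trace}
\lim_{R\to\infty}\frac1{\#\Gamma_R}\sum_{\xi\in\Gamma_R}\frac{\mi\bar\xi}2\,a_\xi(1/8;q)=\sigma\,[\,|q|^2].
\end{equation}
\item The numbers $I_\xi(q)=\frac1{2\pi\mi}\oint_{|b|=1/8}a_\xi(b;q)\dif b$ satisfy
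\begin{equation}\label{action}
\tfrac12|\hat q(\xi)|^2-Ce_q(\xi)^2\le|I_\xi(q)|\le2|\hat q(\xi)|^2+Ce_q(\xi)^2 .
\end{equation}
For each $s\ge0$ there is a function $\varepsilon_s(R)$, independent of $q\in\cK$ and tending to $0$ as $R\to\infty$, such that the errors obey
\begin{equation}\label{err}
\sum_{|\xi|>R}\langle\xi\rangle^{2s}e_q(\xi)^2\le\varepsilon_s(R)\|q\|_{H^s}^2,\qquad R\ge R_0 .
\end{equation}
\end{enumerate}
\end{prop}

We first prove the multilinear bounds behind it. Let $\mathcal G$ be the class of Fourier multipliers whose symbol vanishes at $0$ and is bounded by $4/|k|$. It is closed under transposition. We put $q_\xi=\me^{-\mi\xi\cdot x}q$ and
\[
\rho_q(\xi)=\Big(\sum_{k\ne0}|k|^{-4/3}|\hat q(\xi+k)|^{4/3}\Big)^{3/4}.
\]
By the Hardy-Littlewood-Sobolev inequality, convolution with $|k|^{-4/3}$ maps $\ell^{3/2}(\ZZ^2)$ to $\ell^3(\ZZ^2)$. Since also $|\rho_q-\rho_{q'}|\le\rho_{q-q'}$, we have
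\begin{equation}\label{rho}
\|\rho_q\|_{\ell^4}\lesssim\|q\|_{L^2},\qquad\lim_{R\to\infty}\sup_{q\in\cK}\|\rho_q\|_{\ell^4(|\xi|\ge R)}=0 .
\end{equation}

\begin{lem}\label{lem:chain}
The following holds for all sufficiently large $|\xi|$, uniformly for $q\in\cK$. Let $G_j\in\mathcal G$, and let $f_j\in\{q_\xi,\overline{q_\xi}\}$ act by multiplication. Then
\begin{equation}\label{neumann}
\|G_1f_1\cdots G_nf_n\|_{L^4\to L^4}\lesssim2^{-n}.
\end{equation}
The numbers $c_n=[f_0G_1f_1\cdots G_nf_n1]$ satisfy
\begin{equation}\label{cn}
|c_1|\lesssim\rho_q(\xi),\qquad|c_n|\lesssim2^{-n}\rho_q(\xi)^2\quad(n\ge2).
\end{equation}
If $n\ge2$ is even and the $f_j$ alternate between $q_\xi$ and $\overline{q_\xi}$, then
\begin{equation}\label{cns}
\langle\xi\rangle^s|c_n|\lesssim(n+1)^{s+1}2^{-n}\rho_q(\xi)\big(\rho_{\langle D\rangle^sq}(\xi)+\|q\|_{H^s}\rho_q(\xi)\big).
\end{equation}
\end{lem}
\begin{proof}
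Let $q^\sharp$ be the function with Fourier coefficients $|\hat q|$. The map $q\mapsto q^\sharp$ is continuous on $L^2$, so we may enlarge $\cK$ to be invariant under it. The embedding $H^{1/2}\subset L^4$, H\"older's inequality and the Hausdorff-Young inequality give, respectively,
\begin{equation}\label{basic}
\|G_j\|_{L^{4/3}\to L^4}\lesssim1,\qquad\|f_j\|_{L^4\to L^{4/3}}\le\|q\|_{L^2},\qquad\|G_jf_j1\|_{L^4}\lesssim\rho_q(\xi).
\end{equation}
Two applications of the Hausdorff-Young inequality also show that
\[
\|G_1\me^{\mi\zeta\cdot x}G_2\|_{L^{4/3}\to L^4}\lesssim\|\langle k\rangle^{-1}\langle k+\zeta\rangle^{-1}\|_{\ell^2_k}\to0\qquad\text{as }|\zeta|\to\infty .
\]
Approximating $\cK$ by finitely many trigonometric polynomials, we deduce that
\[
\|G_1f_1G_2\|_{L^{4/3}\to L^4}\to0
\]
uniformly as $|\xi|\to\infty$. For large $|\xi|$, the operator $G_1f_1G_2f_2$ therefore has norm at most $1/4$ on $L^4$. This proves \eqref{neumann}.

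The bound for $c_1$ follows from \eqref{basic}. For $n\ge2$ and any $1\le j\le n-1$, transposition gives
\begin{equation}\label{split}
c_n=\big[f_j\cdot(G_j^tf_{j-1}\cdots G_1^tf_01)\cdot(G_{j+1}f_{j+1}\cdots G_nf_n1)\big].
\end{equation}
We estimate the three factors in $L^2$, $L^4$ and $L^4$. Then \eqref{neumann} and \eqref{basic} give \eqref{cn}.

For \eqref{cns}, expand each $f_j$ in a Fourier series. The frequencies $\zeta_0,\dots,\zeta_n$ of $q$ which contribute satisfy $\xi=\zeta_0-\zeta_1+\dots+\zeta_n$. Hence $\langle\xi\rangle^s\le(n+1)^s\sum_i\langle\zeta_i\rangle^s$. Taking absolute values, we bound $\langle\xi\rangle^s|c_n|$ by $(n+1)^s$ times a sum of $n+1$ expressions of the same form. In the $i$-th one, $q$ is replaced by $\langle D\rangle^sq^\sharp$ in position $i$ and by $q^\sharp$ elsewhere.

If $1\le i\le n-1$, we use \eqref{split} with $j=i$ and obtain $2^{-n}\|q\|_{H^s}\rho_q^2$. If $i=0$ or $i=n$, we use \eqref{split} with any $j$. The weighted factor then acts directly on the constant $1$, and we obtain $2^{-n}\rho_q\rho_{\langle D\rangle^sq}$.
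\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:asym}]
Multiplying $\mu_2$ by $\me^{\mi\xi\cdot x}$, we see that $(a,b+\mi\bar\xi/2)\in\Sigma(q)$ if and only if $(a,b)\in\Sigma(q_\xi)$. For $|a|,|b|\le1/4$ we put
\[
G=\begin{pmatrix}(\db+a)^{-1}&0\\0&(\partial+b)^{-1}\end{pmatrix}P_{\ZZ^2\setminus\{0\}},\qquad Q=\begin{pmatrix}0&q_\xi\\\sigma\overline{q_\xi}&0\end{pmatrix}.
\]
The entries of $G$ belong to $\mathcal G$. A function $\mu\in L^4$ with mean $c\in\CC^2$ gives an element of $\mathcal E_{a,b}(q_\xi)$ exactly when
\[
\mu=c+GQ\mu,\qquad\operatorname{diag}(a,b)\,c=[Q\mu].
\]
By \eqref{neumann}, the first equation has the unique solution $\mu=\sum_{n\ge0}(GQ)^nc$. Define a $2\times2$ matrix $S=S(a,b)$ by $Sc=\sum_{n\ge0}[Q(GQ)^nc]$. It is holomorphic in $(a,b)$, and $(a,b)\in\Sigma(q_\xi)$ if and only if
\begin{equation}\label{det}
(a-S_{11})(b-S_{22})=S_{12}S_{21}.
\end{equation}

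The terms of $S$ are off-diagonal for even $n$ and diagonal for odd $n$. The term $n=0$ contributes $\hat q(\xi)$ to $S_{12}$ and $\sigma\overline{\hat q(\xi)}$ to $S_{21}$. We define
\[
e_q(\xi)=\sup_{|a|,|b|\le1/4}\big(|S_{12}-\hat q(\xi)|+|S_{21}-\sigma\overline{\hat q(\xi)}|\big).
\]
Then \eqref{err} follows from \eqref{cns}, \eqref{rho} and H\"older's inequality. Computing the term $n=1$ and using \eqref{cn}, we also get $e_q\lesssim\rho_q^2$ and
\begin{equation}\label{S11}
S_{11}=\sigma\sum_{\zeta\ne\xi}\frac{|\hat q(\zeta)|^2}{b+\frac\mi2(\bar\xi-\bar\zeta)}+O(\rho_q(\xi)^2).
\end{equation}
Moreover $\eta:=\sup_{|a|,|b|\le1/4}|S|\lesssim|\hat q(\xi)|+\rho_q(\xi)$, which tends to $0$ uniformly on $\cK$ as $|\xi|\to\infty$.

For $|b|=1/8$ and small $\eta$, equation \eqref{det} is equivalent to
\begin{equation}\label{fix}
a=S_{11}+\frac{S_{12}S_{21}}{b-S_{22}} .
\end{equation}
The right hand side is holomorphic in $|a|<1/4$ and of size $O(\eta)$. By Cauchy's estimate it is a contraction of the disc $|a|\le1/8$. This proves that $a_\xi(b;q)$ exists, is unique, and is continuous in $b$.

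\textbf{Proof of (i).} By \eqref{S11} and \eqref{fix}, the average in \eqref{trace} equals
\[
\sigma\sum_\zeta w_R(\zeta)|\hat q(\zeta)|^2+O\Big(\frac1R\sum_{\xi\in\Gamma_R}\big(|\hat q(\xi)|^2+\rho_q(\xi)^2\big)\Big),
\]
where
\[
w_R(\zeta)=\frac1{\#\Gamma_R}\sum_{\xi\in\Gamma_R\setminus\{\zeta\}}\frac{\frac\mi2\bar\xi}{\frac18+\frac\mi2(\bar\xi-\bar\zeta)} .
\]
By Cauchy-Schwarz the error is $O(R^{-1}+\|\rho_q\|_{\ell^4(\Gamma_R)}^2)$, which tends to $0$. We have
\[
|w_R(\zeta)|\lesssim\frac1R\sum_{\xi\in\Gamma_R\setminus\{\zeta\}}|\xi-\zeta|^{-1}\lesssim1,
\]
and $w_R(\zeta)\to1$ for each fixed $\zeta$. Dominated convergence gives \eqref{trace}.

\textbf{Proof of (ii).} The same contraction argument solves $a=S_{11}(a,b)$ for all $|b|<1/4$. The solution $a^0(b)$ is holomorphic, so its integral over $|b|=1/8$ vanishes. We subtract its equation from \eqref{fix} and use $|\partial_aS_{11}|\lesssim\eta$. On $|b|=1/8$ this gives
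\[
a_\xi(b;q)-a^0(b)=(1+O(\eta))\frac{S_{12}S_{21}}b .
\]
Hence
\[
I_\xi(q)=\sigma|\hat q(\xi)|^2+O\big(\eta|\hat q(\xi)|^2+|\hat q(\xi)|e_q(\xi)+e_q(\xi)^2\big).
\]
This implies \eqref{action} if $R_0$ is large.
\end{proof}

\section{Global Well-posedness}\label{sec:global}

\subsection{Compactness of orbits}

\begin{prop}\label{prop:compact}
Let $\mathcal F$ be a set of smooth functions whose closure in $L^2$ is compact and consists of admissible data. Then the solutions of \eqref{DS} with data in $\mathcal F$ are global, and the union of their orbits is precompact in $L^2$.
\end{prop}
\begin{proof}
Let $u_n=\sqrt8\,q_n$ be maximal solutions with data in $\mathcal F$, and let $t_n$ lie in the lifespan of $u_n$. By \eqref{cont}, it suffices to show that $q_n(t_n)$ has a subsequence which converges in $L^2$. Mass is conserved, so we may assume that
\[
q_n(0)\to q^0\ \text{ strongly},\qquad q_n(t_n)\rightharpoonup q^\infty\ \text{ weakly in }L^2 .
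\]
Both sequences satisfy the mass condition of Proposition~\ref{prop:weak}. We apply Proposition~\ref{prop:asym} to the compact set formed by all $q_n(0)$ together with $q^0$ and $q^\infty$.

Fix $|\xi|\ge R_0$, and put $a_n=a_\xi(1/8;q_n(0))$ and $b=1/8+\mi\bar\xi/2$. By Proposition~\ref{prop:iso},
\[
(a_n,b)\in\Sigma(q_n(0))=\Sigma(q_n(t_n)).
\]
Let $a$ be a limit point of the sequence $a_n$, so that $|a|\le1/8$. Proposition~\ref{prop:weak} shows that $(a,b)$ belongs to both $\Sigma(q^0)$ and $\Sigma(q^\infty)$. The uniqueness in \eqref{defa} now gives
\[
a_\xi(1/8;q^0)=a_\xi(1/8;q^\infty),\qquad\forall|\xi|\ge R_0 .
\]
By \eqref{trace}, we conclude that
\[
\|q^\infty\|_{L^2}=\|q^0\|_{L^2}=\lim_{n\to\infty}\|q_n(t_n)\|_{L^2}.
\]
Hence $q_n(t_n)\to q^\infty$ strongly.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:gwp} and~\ref{thm:bound}}
Let $\cK\subset L^2$ be a compact set of admissible data. The set $\mathcal F=\{P_{\le N}\phi\mid\phi\in\cK,\ N\ge1\}$ satisfies the hypothesis of Proposition~\ref{prop:compact}. Thus the corresponding solutions are global and stay in a compact set $\cK^*\subset L^2$.

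Let $u=\sqrt8\,q$ be one of them, and apply Proposition~\ref{prop:asym} to $\cK^*/\sqrt8$. By \eqref{defa}, the number $I_\xi(q(t))$ is determined by $\Sigma(q(t))$, so it is independent of $t$. We use \eqref{action} at the times $t$ and $0$, and then \eqref{err}. For $R\ge R_0$ this gives
\begin{equation}\label{tail}
\|P_{>R}u(t)\|_{H^s}^2\le4\|P_{>R}u(0)\|_{H^s}^2+C\varepsilon_s(R)\big(\|u(0)\|_{H^s}^2+\|u(t)\|_{H^s}^2\big).
\end{equation}
Choose $R$ with $C\varepsilon_s(R)\le1/2$. Since $\|P_{\le R}u(t)\|_{H^s}\le\langle R\rangle^s\|u(0)\|_{L^2}$, we obtain \eqref{Hsbound} for data in $\mathcal F$.

Proposition~\ref{prop:lwp} applies on $\cK^*$ with a uniform time step. Iterating \eqref{lip} and using \eqref{Hsbound}, we find for every bounded interval $I$ that
\begin{equation}\label{glip}
\|u-u'\|_{X^s(I)}\le C(\cK,s,I,B)\|u(0)-u'(0)\|_{H^s},
\end{equation}
whenever both data lie in $\mathcal F$ and have $H^s$ norm at most $B$.

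Now let $\phi\in\cK\cap H^s$. By \eqref{glip}, the solutions with data $P_{\le N}\phi$ converge in $C(I;H^s)\cap X^s(I)$ for every bounded $I$. By \eqref{tri} the limit is a global solution with data $\phi$, and it is unique by Proposition~\ref{prop:lwp}. The estimates \eqref{Hsbound}, \eqref{tail} and \eqref{glip} pass to the limit. Taking for $\cK$ a convergent sequence together with its limit, we get continuous dependence from \eqref{glip}.

Finally, \eqref{Hsbound} and \eqref{tail} show that $\sup_t\|P_{>R}u(t)\|_{H^s}\to0$ as $R\to\infty$. Hence the orbit is precompact in $H^s$. \qed

\subsection{Sharpness of the mass threshold}
From now on $\sigma=-1$. Define the antilinear map $J(v_1,v_2)=(\bar v_2,-\bar v_1)$ on $\CC^2$. Then $J^2=-1$, and $\mathbf v,J\mathbf v$ is an orthogonal basis whenever $\mathbf v\ne0$. In terms of $\mathbf n=(\psi_1,\bar\psi_2)$ and $\mathbf m=J\mathbf n$, the equations $\cD_q\psi=0$ and $\psi_t=\cA\psi$ read
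\begin{equation}\label{frame}
\db\mathbf n=q\,\mathbf m,\qquad\mathbf n_t=2\mi\big(\partial^2\mathbf n+g\,\mathbf n+q_{\bar z}\,\mathbf m-q\,\db\mathbf m\big).
\end{equation}
The next lemma is a form of the classical Darboux transformation, compare~\cite{MS,Schm}. We include the computation.

\begin{lem}\label{lem:darboux}
Let $q$ be a smooth periodic solution of \eqref{DSq}. Let $\mathbf n$ be a smooth solution of \eqref{frame} without zeros, such that $\me^{-a\bar z-\bar az}\mathbf n$ is periodic for some $a\in\CC$. Define $\alpha$ and $p$ by
\begin{equation}\label{defp}
\partial\mathbf n=\alpha\,\mathbf n+p\,\mathbf m .
\end{equation}
Then $\alpha$ and $p$ are periodic, $p$ solves \eqref{DSq}, and
\begin{equation}\label{gauss}
\db\alpha=|p|^2-|q|^2 .
\end{equation}
\end{lem}
\begin{proof}
Periodicity holds because the factor $\me^{a\bar z+\bar az}$ is real. Applying $J$ to the formulas for $\db\mathbf n$ and $\partial\mathbf n$, we get
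\[
\partial\mathbf m=-\bar q\,\mathbf n,\qquad\db\mathbf m=\bar\alpha\,\mathbf m-\bar p\,\mathbf n .
\]
The two components of the identity $\db\partial\mathbf n=\partial\db\mathbf n$ are \eqref{gauss} and
\begin{equation}\label{codazzi}
(\db+\bar\alpha)p=(\partial-\alpha)q .
\end{equation}
The time evolution in \eqref{frame} becomes $\mathbf n_t=2\mi(X\mathbf n+Y\mathbf m)$, where
\[
X=\partial\alpha+\alpha^2+g+q\bar p-p\bar q,\qquad Y=(\partial+\alpha)p+(\db-\bar\alpha)q .
\]
Consequently $\mathbf m_t=-2\mi(\bar X\mathbf m-\bar Y\mathbf n)$. The $\mathbf m$-component of the identity $\partial_t\partial\mathbf n=\partial\mathbf n_t$ is
\[
p_t=2\mi\big((\partial-\alpha)Y+(X+\bar X)p\big).
\]
By \eqref{gauss} the function $\db\alpha$ is real, so $\partial-\alpha$ and $\db-\bar\alpha$ commute. Using \eqref{codazzi}, we find
\begin{align*}
(\partial-\alpha)Y&=(\partial-\alpha)(\partial+\alpha)p+(\db-\bar\alpha)(\db+\bar\alpha)p\\
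&=\partial^2p+\db^2p+(\partial\alpha-\alpha^2+\db\bar\alpha-\bar\alpha^2)p .
\end{align*}
Therefore
\[
p_t=2\mi\big(\partial^2p+\db^2p+(g'+\overline{g'})p\big),\qquad g'=g+2\partial\alpha .
\]
We have $[g']=0$, and $\db g'=2\partial|p|^2$ by \eqref{gauss}. This is \eqref{DSq} for $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blow}]
We construct a smooth solution $q$ of mass at most $\pi+O(\delta^2)$, together with a solution $\mathbf n$ of \eqref{frame} which vanishes at only one point of space-time, up to periods. The function $p$ will blow up at this point.

\textbf{Step 1: the data.} Fix a smooth function $0\le\chi\le1$ which equals $1$ for $|z|\le1$ and is supported in $|z|<2$. For small $\delta>0$ we define a smooth map $\mathbf v\colon\TT^2\to\CC^2$ on the fundamental domain $[-\pi,\pi]^2$ by
\[
v_1=\chi|z|^2+1-\chi+\chi(z/\delta^2)(z^2-|z|^2),\qquad v_2=\delta\chi z .
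\]
Its only zero is $z=0$, and $\mathbf v=(z^2,\delta z)$ near this point. We can thus write $\db\mathbf v=\beta\mathbf v+\gamma J\mathbf v$, where $\beta$ and $\gamma$ are smooth, periodic, and zero near the origin. Let $a=-[\beta]$, and let $f$ be a periodic solution of $\db f=-\beta-a$. Put
\[
\mathbf n_0=\me^{a\bar z+\bar az+f}\,\mathbf v,\qquad q_0=\me^{f-\bar f}\gamma .
\]
Then $\db\mathbf n_0=q_0J\mathbf n_0$, and
\[
|q_0|=|\gamma|=\frac{|v_2\db v_1-v_1\db v_2|}{|\mathbf v|^2}.
\]
For $|z|\le1$ we have $\mathbf v=z(\nu,\delta)$, where $\nu=\bar z+\chi(z/\delta^2)(z-\bar z)$ satisfies $|\nabla\nu|\lesssim1$. In this disc
\[
|q_0|=\frac{\delta|\db\nu|}{\delta^2+|\nu|^2}.
\]
This is $O(1/\delta)$ for $|z|\le2\delta^2$, and it equals $\delta/(\delta^2+|z|^2)$ for $2\delta^2\le|z|\le1$. For $|z|\ge1$ we have $v_1\ge1$, so $|q_0|\lesssim\delta$. Hence
\begin{equation}\label{mass}
\|q_0\|_{L^2}^2\le\int_{\RR^2}\frac{\delta^2\dif x}{(\delta^2+|x|^2)^2}+O(\delta^2)=\pi+O(\delta^2).
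\end{equation}

\textbf{Step 2: the zero disappears.} Proposition~\ref{prop:lwp} has no restriction on the mass, so there is a smooth solution $q$ of \eqref{DSq} near $t=0$ with $q(0)=q_0$. Proposition~\ref{prop:iso}, with $b=\bar a$, extends $\mathbf n_0$ to a smooth solution $\mathbf n$ of \eqref{frame}. Recall that $q_0$ vanishes near the origin. At $(t,z)=(0,0)$ we therefore have
\[
\db\mathbf n=0,\qquad\partial\mathbf n=\me^{f(0)}(0,\delta),\qquad\partial_tn_1=2\mi\,\partial^2n_1=4\mi\,\me^{f(0)}\ne0 .
\]
So the differential of $(t,z)\mapsto\mathbf n$ is injective there, and the zero is isolated in space-time. By compactness of the torus, there is $T>0$ such that $\mathbf n$ has no zeros for $-T\le t<0$.

By Lemma~\ref{lem:darboux}, the function $p$ is a smooth solution of \eqref{DSq} on $[-T,0)$. Integrating \eqref{gauss} over the torus, we get $\|p(t)\|_{L^2}=\|q_0\|_{L^2}$.

\textbf{Step 3: concentration.} Away from $z=0$, the functions $p$ and $\alpha$ in \eqref{defp} are smooth up to $t=0$. Near the origin $\mathbf n_0=z\mathbf w$ with $\mathbf w$ smooth and nonzero. Hence $p(0,\cdot)$ is bounded and $\alpha(0,z)=1/z+O(1)$. By \eqref{gauss} and Stokes' theorem, as $\varrho\to0$,
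\[
\lim_{t\to0^-}\int_{|z|<\varrho}|p(t)|^2\dif x=\int_{|z|<\varrho}|q_0|^2\dif x+\frac1{2\mi}\oint_{|z|=\varrho}\alpha(0,z)\dif z=\pi+O_\delta(\varrho).
\]
It follows that $|p(t)|^2\rightharpoonup\pi\delta_0+|p(0,\cdot)|^2$. We take $u(t)=\sqrt8\,p(t-T)$. By \eqref{mass}, its mass is less than $8\pi+\varepsilon$ when $\delta$ is small.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bar} C. B\"ar, \emph{Lower eigenvalue estimates for Dirac operators}, Math. Ann. 293 (1992), 39--46.

\bibitem{Bou} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I}, Geom. Funct. Anal. 3 (1993), 107--156.

\bibitem{BD} J. Bourgain and C. Demeter, \emph{Decouplings for curves and hypersurfaces with nonzero Gaussian curvature}, J. Anal. Math. 133 (2017), 279--311.

\bibitem{Brown} R. M. Brown, \emph{Estimates for the scattering map associated with a two-dimensional first-order system}, J. Nonlinear Sci. 11 (2001), 459--471.

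\bibitem{DS} A. Davey and K. Stewartson, \emph{On three-dimensional packets of surface waves}, Proc. Roy. Soc. London Ser. A 338 (1974), 101--110.

\bibitem{FA} A. S. Fokas and M. J. Ablowitz, \emph{On the inverse scattering transform of multidimensional nonlinear equations related to first-order systems in the plane}, J. Math. Phys. 25 (1984), 2494--2505.

\bibitem{Godet} N. Godet, \emph{A lower bound on the blow-up rate for the Davey--Stewartson system on the torus}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 30 (2013), 691--703.

\bibitem{GT} N. Godet and N. Tzvetkov, \emph{Strichartz estimates for the periodic non-elliptic Schr\"odinger equation}, C. R. Math. Acad. Sci. Paris 350 (2012), 955--958.

\bibitem{GSa} P. G. Grinevich and P. M. Santini, \emph{The finite-gap method and the periodic Cauchy problem for $(2+1)$-dimensional anomalous waves for the focusing Davey--Stewartson 2 equation}, Russian Math. Surveys 77 (2022).

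\bibitem{GSc} P. G. Grinevich and M. U. Schmidt, \emph{Conformal invariant functionals of immersions of tori into $\RR^3$}, J. Geom. Phys. 26 (1998), 51--78.

\bibitem{HHK} M. Hadac, S. Herr and H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 917--941.

\bibitem{HK1} S. Herr and B. Kwak, \emph{Strichartz estimates and global well-posedness of the cubic NLS on $\TT^2$}, Forum Math. Pi 12 (2024), e14.

\bibitem{HK2} S. Herr and B. Kwak, \emph{Global well-posedness of the cubic nonlinear Schr\"odinger equation on $\TT^2$}, Invent. Math. 245 (2026), 513--629.

\bibitem{HTT} S. Herr, D. Tataru and N. Tzvetkov, \emph{Global well-posedness of the energy-critical nonlinear Schr\"odinger equation with small initial data in $H^1(\TT^3)$}, Duke Math. J. 159 (2011), 329--349.

\bibitem{KM} T. Kappeler and B. Mityagin, \emph{Estimates for periodic and Dirichlet eigenvalues of the Schr\"odinger operator}, SIAM J. Math. Anal. 33 (2001), 113--152.

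\bibitem{KV1} R. Killip and M. Vi\c{s}an, \emph{Scale invariant Strichartz estimates on tori and applications}, Math. Res. Lett. 23 (2016), 445--472.

\bibitem{KV2} R. Killip and M. Vi\c{s}an, \emph{KdV is well-posed in $H^{-1}$}, Ann. of Math. (2) 190 (2019), 249--305.

\bibitem{LSW} R. Liang, S. Shen and Y. Wang, \emph{Sharp Strichartz estimates on quadratic irrational tori}, arXiv:2609.21069.

\bibitem{LZ1} B. Liu and X. Zheng, \emph{On sharp Strichartz estimate for hyperbolic Schr\"odinger equation on $\TT^3$}, arXiv preprint, October 2025.

\bibitem{LZ2} B. Liu and X. Zheng, \emph{Symmetric hyperbolic Schr\"odinger equations on tori}, arXiv:2604.00403.

\bibitem{MS} V. B. Matveev and M. A. Salle, \emph{Darboux Transformations and Solitons}, Springer, Berlin, 1991.

\bibitem{NRT} A. Nachman, I. Regev and D. Tataru, \emph{A nonlinear Plancherel theorem with applications to global well-posedness for the defocusing Davey--Stewartson equation and to the inverse boundary value problem of Calder\'on}, Invent. Math. 220 (2020), 395--451.

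\bibitem{OS} T. Oh and C. Sulem, \emph{On the one-dimensional cubic nonlinear Schr\"odinger equation below $L^2$}, Kyoto J. Math. 52 (2012), 99--115.

\bibitem{Oz} T. Ozawa, \emph{Exact blow-up solutions to the Cauchy problem for the Davey--Stewartson systems}, Proc. Roy. Soc. London Ser. A 436 (1992), 345--349.

\bibitem{Perry} P. A. Perry, \emph{Global well-posedness and long-time asymptotics for the defocussing Davey--Stewartson II equation in $H^{1,1}(\CC)$}, J. Spectr. Theory 6 (2016), 429--481.

\bibitem{Schm} M. U. Schmidt, \emph{A proof of the Willmore conjecture}, arXiv:math/0203224.

\bibitem{Schul} E. I. Schulman, \emph{On the integrability of equations of Davey--Stewartson type}, Theoret. and Math. Phys. 56 (1983), 720--724.

\bibitem{SW} S. Shen and Y. Wang, \emph{Norm inflation for the cubic hyperbolic NLS on $\TT^2$}, arXiv:2606.19309.

\bibitem{Tai1} I. A. Taimanov, \emph{Two-dimensional Dirac operator and the theory of surfaces}, Russian Math. Surveys 61 (2006), 79--159.

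\bibitem{Tai2} I. A. Taimanov, \emph{The Moutard transformation for the Davey--Stewartson II equation and its geometrical meaning}, Math. Notes 110 (2021), 754--766.

\bibitem{Wang} Y. Wang, \emph{Periodic cubic hyperbolic Schr\"odinger equation on $\TT^2$}, J. Funct. Anal. 265 (2013), 424--434.

\end{thebibliography}

\end{document}
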